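\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\L{{\bf L}}
\def\O{{\cal O}}
\def\I{{\cal I}}
\def\E{{\cal E}}
\def\S{{\cal S}}
\def\T{{\cal T}}
\def\ve{\varepsilon}
\def\vp{\varphi}
\def\inn{{\rm in}}
\def\out{{\rm out}}
\def\v{\vskip 1em}
\def\endproof{\hfill$\Box$\v}

\begin{document}
\title{\bf On finite time blow-up for the Broadwell model in three space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the six-velocity Broadwell model of the Boltzmann equation in $\R^3$, and ask whether bounded, nonnegative densities can become infinite in finite time. The answer is affirmative.
(I) There is a continuous, nonnegative solution, defined for $t<0$ and invariant under a discrete rescaling, which becomes unbounded at the origin.
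(II) For every $\alpha<1$ there are nonnegative, compactly supported initial data of class $C^{0,\alpha}$ whose solution blows up at a single point, at the rate $(T-t)^{-1}$.
These are exact solutions. They are generated by a pattern of collisions which reproduces itself on a smaller scale, with the coordinate axes cyclically permuted.
\end{abstract}

\section{Introduction}

One of the oldest unanswered questions of discrete kinetic theory concerns large data in several space dimensions. If the particle densities are initially bounded and nonnegative, must they stay bounded on every finite time interval? We refer to \cite{PI,Tbook} for background.

Global bounds are known in two situations.

{\bf (I)} The solution depends on one space variable. For the Broadwell model, Nishida and Mimura \cite{NM} treated data with small mass, and Crandall and Tartar \cite{T} removed this restriction by means of the entropy. More general models are covered in \cite{Be,Bo}.

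{\bf (II)} The dimension is arbitrary, but the data are close to the vacuum \cite{H,I1} or to a constant equilibrium \cite{K}.

In the opposite direction, growth of the sup norm was exhibited by Illner \cite{I2}. Finite time blow-up is known for the Boltzmann equation with the loss term deleted \cite{IS}, but this is precisely the term that opposes the growth of the densities.

This paper deals with the original model of Broadwell \cite{Br}. Particles move in $\R^3$ with one of the six velocities $\pm e_1,\pm e_2,\pm e_3$. Two particles with opposite velocities can collide, and then leave along a different axis. In suitable units, the densities $u_i^\pm$ satisfy
\begin{equation}\label{B}
\partial_t u_i^\pm\pm\partial_{x_i}u_i^\pm~=~Q_i(u)~\doteq~\sum_{j\ne i}u_j^+u_j^- -2u_i^+u_i^-,\qquad i=1,2,3.
\end{equation}
This system conserves mass, momentum and energy, and obeys the $H$-theorem.

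The closest earlier work is by Bressan and Fonte \cite{BF}, on the four-velocity analogue of (\ref{B}) in the plane. They proved that a singularity, if there is one, cannot be self-similar and must grow faster than $(T-t)^{-1}$. They also sketched a possible blow-up scenario. To our knowledge, the following question has remained open both in the plane and in space.

{\bf (Q)} {\it Consider the Broadwell model with initial data which are
\begin{itemize}
\item nonnegative,
\item bounded, and compactly supported.
\end{itemize}
Can the $\L^\infty$ norm of the solution become infinite in finite time?}
\v

We prove that in three dimensions it can. The data may be taken H\"older continuous with any exponent $\alpha<1$. The singularity is discretely self-similar and has the rate $(T-t)^{-1}$, which is excluded in the plane. We do not decide whether smooth data can produce a singularity, nor do we settle the planar problem.

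Our strategy is borrowed from the study of the p-system by Bressan, Chen and Zhang \cite{BCZ}. One first finds a configuration of waves which is restored after a round of interactions, and then fits infinitely many rounds into a finite time by shrinking the scale. Accumulating interactions also underlie the examples of Jenssen \cite{J}. In \cite{BCZ} the wave speeds had to be modified, so the resulting solutions are approximate. For (\ref{B}), shrinking lengths by a factor $\theta$ is an exact symmetry, provided that the densities are multiplied by $\theta^{-1}$. The task is therefore to obtain this gain from one round of collisions, in spite of the loss terms. Two further ingredients are used:
\begin{itemize}
\item The beams of particles are interlaced like the teeth of two combs. This prevents all collisions outside a prescribed sequence of cells.
\item The strength of each layer in a beam is treated as an unknown. This removes the instability of the quadratic map which leads from one round to the next.
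\end{itemize}

The plan is as follows. Section~2 collects some elementary facts on (\ref{B}). The interaction pattern is described in Section~3, where we also show that unwanted collisions do not occur. The main theorem is stated in Section~4. In Section~5 we solve the equations governing a single round, and in Section~6 we assemble the rounds into a solution.

\section{Elementary properties of the Broadwell model}

Indices of coordinate axes are always understood modulo 3. We write $|x|_1=|x_1|+|x_2|+|x_3|$, and identify the signs $\pm$ with $\pm1$.

\subsection{The Cauchy problem.}
Lines in $t$-$x$ space with velocity $\pm e_i$ are called {\it characteristics}, and we think of them as particle paths. A {\it solution} is a continuous function such that each equation in (\ref{B}) holds along the corresponding characteristics.

The following facts are classical, and follow from Picard iteration along characteristics (see \cite{PI}). Bounded continuous data determine a solution on a maximal interval $[0,T[\,$, bounded on each compact subinterval. It is unique, also among bounded weak solutions, and depends continuously on the data in the sup norm. It is nonnegative if the data are. If $T<\infty$, the solution is unbounded as $t\to T$. Since $Q_i(u)\le 2\|u\|_{\L^\infty}^2$, where the norm is the supremum over all six components, in this case one has
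\begin{equation}\label{rate}
\|u(t,\cdot)\|_{\L^\infty}~\ge~\frac1{2(T-t)}\,.
\end{equation}

Given $0<\theta<1$, set
\[
Rx~\doteq~(x_2,x_3,x_1),\qquad\qquad \S(t,x)~\doteq~(t/\theta,\,Rx/\theta).
\]
If $u$ solves (\ref{B}), so does the function with components $\tilde u_{i+1}^\pm=\theta^{-1}\,u_i^\pm\circ\S$. We shall look for a solution which is left unchanged by this transformation.

\subsection{Characteristic coordinates.}
The singularity will be placed at the origin, so we work on the half space $t<0$. For $\sigma\in\{\pm1\}^3$ define
\[
\ell_\sigma(t,x)~\doteq~\frac{\sigma\cdot x-t}{2}\,.
\]
Along a characteristic with velocity $se_i$, the four functions $\ell_\sigma$ with $\sigma_i=s$ are constant. We call them the {\it invariants} of the particle. The other four decrease at unit rate. The {\it depth} of a point is
\[
d~\doteq~\min_\sigma\ell_\sigma~=~\frac{-t-|x|_1}{2}\,.
\]
It does not increase along any characteristic, and is positive exactly in the backward cone $|x|_1<-t$.

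Fix an axis $i$. The {\it lag} of a particle with velocity $se_i$ is its smallest invariant,
\[
b^s~\doteq~\frac12\Big(sx_i-t-\sum_{j\ne i}|x_j|\Big).
\]
When the two coordinates $x_j$, $j\neq i$, are fixed, we can use $(b^+,b^-)$ in place of $(t,x_i)$. Notice that
\begin{equation}\label{lag}
x_i~=~b^+-b^-,\qquad\qquad d~=~\min\{b^+,b^-\}.
\end{equation}
The particle is {\it incoming} as long as $sx_i<0$. Its depth is then constant and equal to its lag. Afterwards it is {\it outgoing}: its depth decreases at unit rate, and its lag equals $d+|x_i|$.

\section{A periodic interaction pattern}

\subsection{Outline of the construction.}
This subsection is only a guide, and none of the proofs rely on it.

Let $\theta\ll\rho\ll1$. Consider two opposite beams, moving parallel to the $x_3$-axis on the lines where $|x_1|\approx1$ and $|x_2|\approx\theta$. Each beam consists of layers. The $n$-th layer, $n\ge2$, has lag $\approx\theta^n$ and density $\approx B\rho^{n-2}$. We call the layer $n=2$ {\it thick}, and the others {\it thin}.

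A thin layer meets the opposite thick layer at $|x_3|\approx\theta^2$. Since the depth is constant there, the zone of collisions slides toward the plane $x_1=0$ with unit speed. Particles created with this same velocity remain in the zone for a time of order one, and their density builds up to $\approx B^2\rho^{n-2}$. On the other hand, the colliding particles cross the zone in a time $\O(\theta^2)$, and only a fraction $\O(B\theta^2)$ of them is lost.

Choose $B\approx(\rho\theta)^{-1}$. The loss is then small, and we obtain two new beams parallel to the $x_1$-axis. They look like the old ones, with lengths multiplied by $\theta$ and densities by $\theta^{-1}$. The layer $n=3$ has become the thick one, and the cycle can start again.

The two thick layers must not be allowed to meet. Over the following rounds, their products would form a dense gas and absorb the beams. We thus arrange that each line carries a thick layer in one direction and thin layers in the other, the two directions being exchanged from one bundle of lines to the next.

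\subsection{Cells and weights.}
Fix $0<\eta\le1/20$ and $0<\theta\le\eta^2$, and set
\[
I\doteq[1-\eta,\,1+\eta],\qquad\qquad J\doteq[1-2\eta,\,1+2\eta].
\]
For $k\in\Z$, the $k$-th {\it cell} is
\begin{equation}\label{cell}
K_k~\doteq~\Big\{(t,x)\,;~~|x_{n+1}|\in\theta^nJ~\hbox{ for }n=k,k+1,k+2,\quad 0<d\le2\theta^{k+3}\Big\}.
\end{equation}
One has $\S(K_k)=K_{k-1}$, and $-2\theta^k<t<-\theta^k/2$ on $K_k$. Hence the cells follow one another in time and accumulate at the origin.

Next, define
\[
\psi_+(r)\doteq\big(1-4\,{\rm dist}(r,2\Z)\big)_+\,,\qquad\qquad \psi_-(r)\doteq\psi_+(r+1),
\]
\[
h_\pm(\ell)~\doteq~\Big(1-\frac{|\ell-1|}{\eta}\Big)_+\,\psi_\pm(\ell/\theta).
\]
The functions $h_\pm$ take values in $[0,1]$ and vanish outside $I$. Their graphs are two interlaced combs:
\begin{equation}\label{comb}
h_+(\ell)\,h_-(\ell')\ne0\qquad\Longrightarrow\qquad|\ell-\ell'|\ge\theta/2 .
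\end{equation}
Placing one comb at each scale, we set
\begin{equation}\label{om}
\omega_\sigma(\ell)~\doteq~\sum_{n\in\Z}h_{\sigma_{n+2}}(\theta^{-n}\ell).
\end{equation}
This function vanishes for $\ell\le0$. On $[2\theta^{n+1},2\theta^n]$ only the $n$-th term is present. Finally, we introduce the {\it weights}
\[
W_i^s~\doteq~\prod_{\sigma_i=s}\omega_\sigma(\ell_\sigma),\qquad\qquad
\Omega~\doteq~\prod_\sigma\omega_\sigma(\ell_\sigma).
\]
By construction, $W_i^s$ is constant along characteristics with velocity $se_i$. Moreover, $\omega_\sigma(\theta\ell)=\omega_{R\sigma}(\ell)$ and $\ell_\sigma=\theta\,\ell_{R\sigma}\circ\S$. Therefore
\begin{equation}\label{Wsym}
\Omega=W_i^+W_i^-,\qquad\quad W_{i+1}^s=W_i^s\circ\S,\qquad\quad\Omega=\Omega\circ\S .
\end{equation}

\subsection{Collisions occur only inside the cells.}

\begin{lemma}\label{l:sel}
Let $S_1,S_2,S_3$ be continuous functions on $\{t<0\}$, which vanish outside $\bigcup_kK_k$ and at all points where $\Omega=0$. Define
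\begin{equation}\label{duh}
u_i^s(t,x)~\doteq~\int_0^\infty S_i(t-r,\,x-rse_i)\,dr .
\end{equation}
Then $u_i^s=0$ wherever $W_i^s=0$. Moreover, $u_i^+u_i^-=0$ outside $\bigcup_kK_k$, for $i=1,2,3$.
\end{lemma}

{\bf Proof.} {\bf 1.} By (\ref{cell}), the two transversal coordinates of a characteristic determine which cells it can meet, and there are at most two of them. Hence (\ref{duh}) is well defined. If $W_i^s=0$ at a point, then $\Omega=0$ along the whole characteristic through it. This proves the first statement.

Now assume that $u_i^+u_i^-\ne0$ at a point $P=(t,x)$. Then $\Omega(P)\ne0$, so that $b^\pm>0$. In addition, both backward characteristics from $P$ with velocities $\pm e_i$ meet some cell. After applying a power of $\S$, we are in one of the two cases below. Indeed, a line parallel to $e_1$ which meets $K_0$ is mapped by $\S$ into a line of the first kind.
\v
{\bf 2.} CASE 1: $i=3$, $|x_1|\in J$, $|x_2|\in\theta J$. Only $K_{-1}$ and $K_0$ can be met. In the coordinates (\ref{lag}) they are given by
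\[
\begin{array}{ll}
K_{-1}:\quad&|b^+-b^-|\in\theta^{-1}J,\qquad 0<\min\{b^+,b^-\}\le2\theta^2,\\[2mm]
K_0:&|b^+-b^-|\in\theta^{2}J,\qquad\ \ 0<\min\{b^+,b^-\}\le2\theta^3.
\end{array}
\]
Observe that both lags are $\le2\theta^2$ on $K_0$.

Suppose first that $b^+,b^-\le2\theta^2$ at $P$. The numbers $|x_2|+b^\pm$ are the values of $\ell_\sigma$ for
$\sigma=(-{\rm sign}\,x_1,\ {\rm sign}\,x_2,\ \pm1)$.
They lie in $[2\theta^2,2\theta]$, where $\omega_\sigma(\ell)=h_{\sigma_3}(\ell/\theta)$. Since $\Omega(P)\ne0$, (\ref{comb}) yields
\[
|b^+-b^-|~\ge~\theta^2/2 .
\]
Again because $\Omega(P)\neq 0$, each lag belongs to an interval $\theta^nI$ with $n\ge2$. By the above inequality, exactly one of the two lies in $\theta^2I$, and the other is $\le2\theta^3$. Hence $P\in K_0$.

Otherwise, assume for example that $b^+>2\theta^2$ at $P$. Along the backward characteristic with velocity $e_3$, the lag $b^+$ is constant and $b^-$ increases. This line can only meet $K_{-1}$, and only at a point where $b^-\le2\theta^2$. At $P$ we thus have
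\[
b^-\le2\theta^2,\qquad\qquad x_3=b^+-b^-\ge\theta^{-1}(1-2\eta).
\]
Along the other backward characteristic $x_3$ increases. Since this line also meets a cell, $x_3\le\theta^{-1}(1+2\eta)$ at $P$. Hence $P\in K_{-1}$.
\v
{\bf 3.} CASE 2: $i=2$, $|x_1|\in J$, $|x_3|\in\theta^2J$. Only $K_0$ can be met, and it is given by
\[
|b^+-b^-|\in\theta J,\qquad\qquad0<\min\{b^+,b^-\}\le2\theta^3 .
\]
Suppose that $b^+,b^-\le2\theta^3$ at $P$. The numbers $|x_1|+b^\pm$ are the values of $\ell_\sigma$ for $\sigma=({\rm sign}\,x_1,\ \pm1,\ -{\rm sign}\,x_3)$. They lie in $[2\theta,2]$, where $\omega_\sigma=h_{\sigma_2}$. Then (\ref{comb}) gives $|b^+-b^-|\ge\theta/2$, a contradiction.

Hence one of the lags is larger, say $b^+>2\theta^3$. As in the previous step, the backward characteristic with velocity $e_2$ shows that $b^-\le2\theta^3$ and $x_2\ge\theta(1-2\eta)$. The other one shows that $x_2\le\theta(1+2\eta)$. Hence $P\in K_0$.
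\endproof

\section{Solutions with finite time blow-up}

We can now state our main result.

\begin{theorem}\label{t:main}
Let $0<\alpha<1$. There exist $\theta\in\,]0,1[$ and a constant $C$ with the following properties.
\begin{itemize}
\item[(i)] The system (\ref{B}) has a nonzero solution on $\{t<0\}\times\R^3$ such that
\begin{equation}\label{dss}
u_{i+1}^\pm(t,x)=\frac1\theta\,u_i^\pm\Big(\frac t\theta,\frac{Rx}\theta\Big),\qquad\qquad
0\le u_i^\pm(t,x)\le\frac{C}{|t|+|x|}\,.
\end{equation}
\item[(ii)] There are nonnegative, compactly supported initial data $\bar u\in C^{0,\alpha}(\R^3;\R^6)$, with $\bar u_1^\pm=\bar u_2^\pm=0$, for which the maximal interval of existence is $[0,2[\,$. On this interval the solution satisfies
\begin{equation}\label{bu}
\|u(t,\cdot)\|_{\L^\infty}\ge\frac1{2(2-t)}\,,\qquad\qquad 0\le u_i^\pm(t,x)\le\frac{C}{2-t+|x|}\,.
\end{equation}
\end{itemize}
\end{theorem}

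The proof occupies the next two sections.

\begin{remark}{\rm
Replacing $\bar u(x)$ by $\Lambda\bar u(\Lambda x)$, one obtains the blow-up time $2/\Lambda$, while the total mass is multiplied by $\Lambda^{-2}$. In contrast with the one-dimensional case \cite{NM}, a small mass thus does not prevent blow-up.}
\end{remark}

\begin{remark}{\rm
The theorem also limits the estimates which can hold for smooth solutions. The mollifications of $\bar u$ are nonnegative, have uniformly bounded supports and $C^{0,\alpha}$ norms, and converge uniformly to $\bar u$. By continuous dependence, the corresponding solutions attain arbitrarily large values before time $t=2$. Hence no a priori $\L^\infty$ bound can depend only on the time, the support, and the $C^{0,\alpha}$ norm of the data.}
\end{remark}

\section{Interaction estimates}

From now on $\alpha$ is fixed, and $\theta$ is so small that $\theta^\alpha\le1/2$. We set
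\begin{equation}\label{par}
\rho\doteq\frac{\theta^\alpha}2\,,\qquad\kappa\doteq\frac\eta{50}\,,\qquad B\doteq\frac1{\kappa\rho\theta}\,,\qquad\ve\doteq\frac\theta\rho=2\theta^{1-\alpha}.
\end{equation}
Notice that $\ve\to0$ as $\theta\to0$. This is where the assumption $\alpha<1$ enters.

\subsection{The equations inside a cell.}
The cell $K_0$ has one component in each octant. We label these by $\nu\in\{\pm1\}^3$, where $\nu_i={\rm sign}\,x_i$, and write $\nu'\doteq(\nu_1,\nu_2,-\nu_3)$. On each component we use the coordinates
\[
\xi_i=\theta^{1-i}|x_i|\in J\quad(i=1,2,3),\qquad\qquad y=\theta^{-3}d\in\,]0,2].
\]
Here $\ell_\sigma=d+\sum|x_i|$, where the sum ranges over the indices such that $\sigma_i=\nu_i$. The weights of incoming and outgoing particles are
\[
W_i^\inn\doteq W_i^{-\nu_i},\qquad\qquad W_i^\out\doteq W_i^{\nu_i},
\]
and the same notation is used for the densities.

For each $\nu$, the unknowns are
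\begin{itemize}
\item a function $\Phi_\nu$ on $J^2\times\,]0,2]$, describing the shape of the beam which arrives from the octant $\nu$;
\item a function $\lambda_\nu$ on $]0,2]$, describing the amplification of its layers;
\item functions $a_i,c_i,p_i$ on $J^3\times\,]0,2]$, for $i=1,2,3$. Their dependence on $\nu$ is not displayed.
\end{itemize}
The strengths $z_\nu$ of the layers are determined recursively by
\begin{equation}\label{z}
z_\nu(y)=1\quad\hbox{for }2\theta<y\le2,\qquad\qquad
z_\nu(\theta y)=\rho\,\frac{z_{R\nu}(y)}{\lambda_\nu(y)}\quad\hbox{for }0<y\le2 .
\end{equation}
For brevity we write $Z\doteq z_\nu(\theta y)/\rho$. The densities on $K_0$ will turn out to be
\begin{equation}\label{ans}
\begin{array}{ll}
u_1^\inn=\kappa B^2\rho Z\,W_1^\inn a_1\,,\qquad\qquad&u_1^\out=\rho\theta^3B^2\,W_1^\out c_1\,,\\[2mm]
u_2^\inn=\theta B^2\rho Z\,W_2^\inn a_2\,,&u_2^\out=\rho\theta^3B^2\,W_2^\out c_2\,,\\[2mm]
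u_3^\inn=B\rho Z\,W_3^\inn a_3\,,&u_3^\out=B\,W_3^\out c_3\,.
\end{array}
\end{equation}
By (\ref{Wsym}) and (\ref{par}), these formulas imply
\begin{equation}\label{Qans}
u_i^+u_i^-=B^2\rho Z\,\Omega\,p_i\,,\qquad Q_i(u)=B^2\rho Z\,\Omega\,q_i\,,\qquad q_i\doteq\sum_{j\ne i}p_j-2p_i\,,
\end{equation}
provided that
\begin{equation}\label{p}
p_1=\frac\ve\kappa\,a_1c_1\,,\qquad\quad p_2=\frac{\theta\ve}{\kappa^2}\,a_2c_2\,,\qquad\quad p_3=a_3c_3\,.
\end{equation}

Integration along incoming and outgoing characteristics is expressed by the operators
\[
\I_iF(\xi,y)\doteq\int_{0}^{1+2\eta-\xi_i}F(\xi+re_i,\,y)\,dr,
\]
\[
\E_iF(\xi,y)\doteq\int_y^2F\Big(\pi\big(\xi-\theta^{4-i}(y'-y)e_i\big),\,y'\Big)\,dy',
\]
where $\pi$ is the nearest point projection onto $J^3$. We require that
\begin{equation}\label{ac}
\begin{array}{l}
a_1=\kappa^{-1}\,\I_1(W_1^\out q_1),\qquad\qquad a_2=\I_2(W_2^\out q_2),\\[2mm]
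a_3=\Phi_\nu(\xi_1,\xi_2,\theta y)+\ve\kappa^{-1}\,\I_3(W_3^\out q_3),\\[2mm]
c_1=\E_1(ZW_1^\inn q_1),\qquad\qquad\quad\ c_2=\E_2(ZW_2^\inn q_2),\\[2mm]
c_3=\Phi_{\nu'}(\xi_1,\xi_2,\xi_3+\theta y)+\theta^2\kappa^{-1}\,\E_3(ZW_3^\inn q_3).
\end{array}
\end{equation}
The last equation states that the beam which leaves the cell has the same shape as the one which entered:
\begin{equation}\label{close}
G_\nu(\xi_2,\xi_3,y)~\doteq~\frac1\kappa\int_JW_1^\out q_1\,d\xi_1~=~\lambda_\nu(y)\,\Phi_{R\nu}(\xi_2,\xi_3,y).
\end{equation}

\subsection{Solving the cell equations.}
The unknown functions are defined on products of the intervals $J$ and $]0,2]$. On these domains we use the distance $\sum_i|\xi_i-\xi_i'|+|\ln y-\ln y'|$. Given $0<\delta\le1$, the norm
\[
\|F\|~\doteq~\sup|F|+\delta\,{\rm Lip}(F)
\]
makes the bounded, complex valued Lipschitz functions into a Banach algebra.

\begin{proposition}\label{p:fix}
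If first $\eta$, then $\theta$, and finally $\delta$ are chosen small enough, the system (\ref{z}), (\ref{p}), (\ref{ac}), (\ref{close}) has a real solution. All the functions $\Phi_\nu,\lambda_\nu,a_i,c_i,p_i$ have finite norm, and
\[
\|\Phi_\nu-1\|\le\frac12\,,\qquad\qquad\|\lambda_\nu-1\|\le\frac12\,.
\]
\end{proposition}

{\bf Proof.} In this proof, $\O(1)$ denotes a quantity whose norm is bounded independently of $\eta,\theta,\delta$.
\v
{\bf 1.} We first examine the kernel in (\ref{close}). By (\ref{om}),
\[
W_1^\out=h_{-\nu_2}(\zeta)\,h_{-\nu_2}(\zeta+\theta^2\xi_3)\,h_{\nu_2}(\zeta+\theta\xi_2)\,h_{\nu_2}(\zeta+\theta\xi_2+\theta^2\xi_3),
\]
where $\zeta=\xi_1+\theta^3y$. The functions $h_\pm$ have Lipschitz constant $\le5/\theta$, and satisfy $|h_s(\ell+\theta)-h_{-s}(\ell)|\le\theta/\eta$. Since $|\xi_2-1|\le2\eta$ and $\theta\le\eta^2$, it follows that
\[
\sup\big|W_1^\out-h_{-\nu_2}^4(\xi_1)\big|=\O(1)\,\eta .
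\]
The mean value of $\psi_\pm^4$ is $1/20$, and $\int(1-|r|)_+^4\,dr=2/5$. Averaging over periods of length $2\theta$, we obtain $\int h_\pm^4=\kappa+\O(1)\,\theta=\kappa\,(1+\O(1)\eta)$. Let $\mu_s$ be the probability measure on $J$ with density
\[
m_s~\doteq~h_{-s}^4\Big/\int h_{-s}^4\,.
\]
The previous estimates show that $\sup|\kappa^{-1}W_1^\out-m_{\nu_2}(\xi_1)|=\O(1)$.

Given $\eta$ and $\theta$, we choose $\delta$ so that $\delta\,{\rm Lip}(F)\le1$ for the following finitely many functions:
\begin{itemize}
\item $h_\pm$, as functions on $]0,2]$;
\item the factors $\omega_\sigma(\ell_\sigma)$, as functions of $(\xi,y)$ on each component of $K_0$;
\item the differences $\kappa^{-1}W_1^\out-m_{\nu_2}(\xi_1)$.
\end{itemize}
All of these are Lipschitz. In particular $\omega_{-\nu}(\theta^3y)$ is Lipschitz with respect to $\ln y$, because it is a sum of dilates of $h_\pm$ with disjoint supports. With this choice all weights have norm $\O(1)$. Since $J$ has length $4\eta$, for every $F$ we obtain
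\begin{equation}\label{ker}
\frac1\kappa\int_JW_1^\out F\,d\xi_1~=~\int_JF\,d\mu_{\nu_2}(\xi_1)+\O(1)\,\eta\,\|F\|.
\end{equation}

Averaging one variable with respect to $\mu_s$ does not increase the norm. The operators $\I_i$ and $\E_i$, and the substitutions made in (\ref{ac}), have norm $\O(1)$. Indeed, $|y-y'|\le2|\ln y-\ln y'|$, the projection $\pi$ is a contraction, $\xi_3+\theta y\in[1/2,2]$, and a moving endpoint of integration adds only a multiple of $\sup|F|$ to the Lipschitz constant.
\v
{\bf 2.} Assume that $\|\lambda_\nu-1\|<1/2$ for all $\nu$, so that $\|1/\lambda_\nu\|\le2$. On the interval $]2\theta^{n+1},2\theta^n]$, $n\ge0$, the recursion (\ref{z}) gives
\begin{equation}\label{zn}
z_\nu(y)=\rho^n\prod_{j=1}^{n}\frac1{\lambda_{R^{j-1}\nu}(\theta^{-j}y)}\,.
\end{equation}
Restricted to this interval, $z_\nu$ has norm $\le(2\rho)^n=\theta^{\alpha n}$, and $Z=z_{R\nu}/\lambda_\nu$ has norm $\le2\theta^{\alpha n}$.

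Each weight $W_i^\inn$ contains the factor $\omega_{-\nu}(\theta^3y)$. On the same interval this factor equals $h_\pm(\theta^{-n}y)$, and vanishes near both endpoints. Hence $Z\,\omega_{-\nu}(\theta^3y)$ is the sum of a series whose $n$-th term has norm $\le4\theta^{\alpha n}$. We conclude that
\begin{equation}\label{ZW}
\|ZW_i^\inn\|=\O(1),
\end{equation}
and that $ZW_i^\inn$ depends holomorphically on the functions $\lambda_\nu$.
\v
{\bf 3.} We now write the system as a fixed point problem. Set
\[
\Phi_\nu=1+\vp_\nu\,,\qquad\qquad\bar\vp_\nu(\xi_2,y)\doteq\int\vp_\nu(\xi_1,\xi_2,y)\,d\mu_{\nu_2}(\xi_1).
\]
The factorization in (\ref{close}) will be fixed by the normalization
\begin{equation}\label{norm}
\int\bar\vp_\nu(\xi_2,y)\,d\mu_{-\nu_3}(\xi_2)=0\qquad\hbox{for all }y\in\,]0,2].
\end{equation}
Moreover, on each component of $K_0$ we write
\[
p_1=g_1\,,\qquad p_2=g_2\,,\qquad p_3=\Pi+g_3\,,
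\]
where
\[
\Pi~\doteq~\Phi_\nu(\xi_1,\xi_2,\theta y)\,\Phi_{\nu'}(\xi_1,\xi_2,\xi_3+\theta y).
\]
Let ${\cal X}$ be the complex Banach space of all families $X=(\vp_\nu,\ \lambda_\nu-1,\ g_i)$ satisfying (\ref{norm}), with
\[
\|X\|_{\cal X}~\doteq~\max_{\nu,i}\Big\{\eta^{-1/2}\|\vp_\nu\|,~~\eta^{-3/4}\|\bar\vp_\nu\|,~~2\|\lambda_\nu-1\|,~~\eta^{-1}\|g_i\|\Big\}.
\]
For $\|X\|_{\cal X}<1$, compute $q_i$, $a_i$, $c_i$ and $G_\nu$ by the formulas in (\ref{Qans}), (\ref{ac}) and (\ref{close}). Then define $\T X=(\hat\vp_\nu,\ \hat\lambda_\nu-1,\ \hat g_i)$ by
\[
\hat g_1=\frac\ve\kappa\,a_1c_1\,,\qquad\quad\hat g_2=\frac{\theta\ve}{\kappa^2}\,a_2c_2\,,\qquad\quad\hat g_3=a_3c_3-\Pi\,,
\]
\[
\hat\lambda_\nu(y)=\iint G_\nu\,d\mu_{\nu_3}(\xi_2)\,d\mu_{-\nu_1}(\xi_3),\qquad\qquad\hat\vp_{R\nu}=\frac{G_\nu}{\hat\lambda_\nu}-1 .
\]
We shall see that $\hat\lambda_\nu$ is close to 1. Since $R\nu=(\nu_2,\nu_3,\nu_1)$, the functions $\hat\vp_{R\nu}$ satisfy (\ref{norm}). A fixed point of $\T$ is a solution of our system.
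\v
{\bf 4.} We claim that $\|\T X\|_{\cal X}\le1/4$ whenever $\|X\|_{\cal X}<1$.

Clearly $\Pi$ and $q_i$ are $\O(1)$. We can assume that $\ve\le\kappa$. By (\ref{ac}) and (\ref{ZW}), $a_1=\O(1)\kappa^{-1}$, while $a_2,c_1,c_2$ are $\O(1)$. Furthermore, $a_3$ and $c_3$ differ from the two factors of $\Pi$ by $\O(1)\,\ve/\kappa$. Therefore
\begin{equation}\label{e1}
\hat g_i=\O(1)\,\ve\,\kappa^{-2}.
\end{equation}

Next, observe that $q_1=\Pi+\O(1)\eta$, and that the product of $\vp_\nu$ and $\vp_{\nu'}$ is $\O(1)\eta$. Since $\nu'_2=\nu_2$, from (\ref{ker}) we obtain
\begin{equation}\label{G}
G_\nu~=~1+\bar\vp_\nu(\xi_2,\theta y)+\bar\vp_{\nu'}(\xi_2,\xi_3+\theta y)+\O(1)\,\eta .
\end{equation}
We now average over $\xi_2$ with respect to $\mu_{\nu_3}$. Since $-\nu'_3=\nu_3$, the term containing $\bar\vp_{\nu'}$ drops out by (\ref{norm}). Hence
\[
\int G_\nu\,d\mu_{\nu_3}(\xi_2)=1+f(y)+\O(1)\,\eta,\qquad\quad f(y)\doteq\int\bar\vp_\nu(\xi_2,\theta y)\,d\mu_{\nu_3}(\xi_2).
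\]
The function $f$ does not depend on $\xi_3$. A further average thus gives
\[
\hat\lambda_\nu~=~1+f+\O(1)\,\eta~=~1+\O(1)\,\eta^{3/4}.
\]
Together with (\ref{G}), these identities imply
\begin{equation}\label{e2}
\hat\vp_{R\nu}=\O(1)\,\eta^{3/4},\qquad\qquad
\overline{\hat\vp}_{R\nu}=\frac1{\hat\lambda_\nu}\Big(\int G_\nu\,d\mu_{\nu_3}(\xi_2)-\hat\lambda_\nu\Big)=\O(1)\,\eta .
\end{equation}
Altogether,
\[
\|\T X\|_{\cal X}~=~\O(1)\,\big(\eta^{1/4}+\ve\,\eta^{-3}\big).
\]
The claim follows by choosing first $\eta$ and then $\theta$ small enough.
\v
{\bf 5.} The map $\T$ is built from bounded multilinear operations, inversions in a Banach algebra, and the maps in step {\bf 2}. Hence it is holomorphic on the open unit ball. We conclude by a standard argument (compare \cite{EH}). For $\|X\|_{\cal X}\le1/4$, Cauchy's estimate gives
\[
\|D\T(X)\|~\le~\frac{1/4}{3/4}~=~\frac13\,.
\]
Thus $\T$ is a strict contraction of the closed ball of radius $1/4$ into itself. Since it preserves real families, its fixed point is real.
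\endproof

\section{Proof of the main theorem}

Fix $\eta,\theta,\delta$ and the functions provided by Proposition~\ref{p:fix}. Observe that $\Phi_\nu$, $\lambda_\nu$ and $z_\nu$ are all positive. From now on, constants may depend on $\eta,\theta,\delta$.
\v
{\bf 1.} On $K_0$ we define the sources
\[
S_i~\doteq~B^2\rho Z\,\Omega\,q_i\,.
\]
We extend them to the other cells by the rule $S_{i+1}=\theta^{-2}\,S_i\circ\S$, and set $S_i=0$ outside the cells.

These functions are continuous for $t<0$. Indeed, $\Omega$ vanishes where $\xi_i=1\pm2\eta$, and near the values $y=2\theta^n$ where $Z$ may jump. Moreover, $Z\to0$ uniformly as $y\to0$, by (\ref{zn}).

Define $u$ by (\ref{duh}). This is a continuous function with
\begin{equation}\label{tr}
\partial_tu_i^\pm\pm\partial_{x_i}u_i^\pm=S_i
\end{equation}
along characteristics, and it satisfies the identity in (\ref{dss}).

The set $K_k$ is contained in $\{|t|+|x|_1\le4\theta^k\}$, and the quantity $|t|+|x|_1$ does not increase along characteristics while $t<0$. Therefore the contribution of $K_k$ to (\ref{duh}) is supported in this same set. By scaling, it is bounded by $C\theta^{-k}$. Summing over $k$, we obtain
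\begin{equation}\label{up}
|u(t,x)|~\le~\frac C{|t|+|x|}\,.
\end{equation}
\v
{\bf 2.} We compute the beam which leaves a cell. Take an incoming particle parallel to $e_1$ which crosses $K_0$ in the octant $\nu$, with coordinates $(\xi_2,\xi_3,y)$. It has met no earlier cell. By (\ref{close}), (\ref{z}) and the identity $\kappa B\rho=\theta^{-1}$, after the crossing its density is
\[
\kappa B^2\rho Z\,W_1^\inn\,G_\nu~=~\theta^{-1}B\,z_{R\nu}(y)\,\Phi_{R\nu}(\xi_2,\xi_3,y)\,W_1^\inn .
\]
We now apply the symmetry $\S$, which maps $K_0$ onto $K_{-1}$ and the octant $\nu$ onto $R\nu$. The result is the following. A particle with
\[
\hbox{velocity }-\nu_3e_3\,,\qquad x_1=\nu_1\xi_1\,,\qquad x_2=\nu_2\theta\xi_2\,,\qquad\hbox{lag }\theta^2\beta,
\]
where $\xi_1,\xi_2\in J$ and $0<\beta\le2$, leaves $K_{-1}$ with density
\begin{equation}\label{beam}
B\,z_\nu(\beta)\,\Phi_\nu(\xi_1,\xi_2,\beta)\,W_3^{-\nu_3}.
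\end{equation}
\v
{\bf 3.} We claim that (\ref{ans}) holds on $K_0$. Take a point of $K_0$ in the octant $\nu$, and follow the six characteristics backward in time. Those parallel to $e_1$ and $e_2$ meet no earlier cell, while those parallel to $e_3$ also cross $K_{-1}$.

The incoming particle parallel to $e_3$ has lag $d=\theta^3y$. By (\ref{beam}) with $\beta=\theta y$, the contribution of $K_{-1}$ to its density is
\[
B\rho Z\,W_3^\inn\,\Phi_\nu(\xi_1,\xi_2,\theta y).
\]
The outgoing one comes from the octant $\nu'$, and has lag $d+|x_3|=\theta^2(\xi_3+\theta y)$. Since $z_{\nu'}(\xi_3+\theta y)=1$, the contribution of $K_{-1}$ is
\[
B\,W_3^\out\,\Phi_{\nu'}(\xi_1,\xi_2,\xi_3+\theta y).
\]

It remains to integrate the sources inside $K_0$. Along an incoming characteristic, $y$, $Z$ and $W_i^\inn$ are constant, and $|dt|=\theta^{i-1}|d\xi_i|$. The integral of $S_i$ is thus
\begin{equation}\label{i1}
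\theta^{i-1}B^2\rho Z\,W_i^\inn\;\I_i(W_i^\out q_i).
\end{equation}
Along an outgoing characteristic, $W_i^\out$ and $|x_i|+d$ are constant, and $|dt|=\theta^3|dy|$. Going backward, the line leaves $K_0$ for good once $y>2$. The integral of $S_i$ is
\begin{equation}\label{i2}
\rho\theta^3B^2\,W_i^\out\;\E_i(ZW_i^\inn q_i).
\end{equation}
Indeed, if $W_i^\out=0$ both quantities vanish. If $W_i^\out\ne0$, then $|x_i|+d\in\theta^{i-1}I$. In this case $\xi_i\ge1-\eta-2\theta$ along the whole segment, so the projection $\pi$ in the definition of $\E_i$ acts as the identity.

Since $B\theta^2=\ve/\kappa$ and $B\rho\theta^3=\theta^2/\kappa$, adding these contributions and using (\ref{ac}) we obtain precisely (\ref{ans}).
\v
{\bf 4.} By (\ref{Qans}), we now have $Q_i(u)=S_i$ on $K_0$. By symmetry, the same is true on every cell. Outside the cells $S_i=0$, and Lemma~\ref{l:sel} shows that $Q_i(u)=0$ as well. In view of (\ref{tr}), $u$ is a solution of (\ref{B}) for $t<0$.

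This solution is not identically zero. To see this, it suffices to find a particle for which the weight in (\ref{beam}) is positive. Its four invariants are $b$, $b+|x_2|$, $b+|x_1|$ and $b+|x_1|+|x_2|$, where $b$ is the lag. We choose, in this order:
\begin{itemize}
\item $b\in\theta^2I$ such that the first factor of the weight is positive;
\item $|x_2|=\theta+\O(1)\theta^2$ such that the second factor is positive;
\item $|x_1|=1+\O(1)\theta$ such that $b+|x_1|$ is the center of a tooth of the third factor.
\end{itemize}
The fourth factor is the opposite comb, evaluated at a point shifted by $\theta+\O(1)\theta^2$. Hence it is positive too.
\v
{\bf 5.} To obtain compactly supported data, set $v_i^s\doteq u_i^s$ on those characteristics whose four invariants are all $<2$, and $v_i^s\doteq0$ on the others. The function $v$ is continuous, because $W_i^s$, and hence $u_i^s$, vanishes when an invariant is close to $2$.

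Let $-2\le t<0$. Inside the cone $\{d>0\}$ one has $\ell_\sigma=-t-\ell_{-\sigma}<2$, so that $v=u$. Outside the cone, $Q_i(v)=Q_i(u)=0$. Therefore $v$ solves (\ref{B}) on $[-2,0[\,\times\R^3$.

We now identify $\bar u\doteq v(-2,\cdot)$. At time $t=-2$, only the cells $K_k$ with $k\le-1$ have contributed. Every particle issuing from $K_k$ has an invariant $\ge\theta^k(1-2\eta)$, except for the incoming particles parallel to $e_{k+1}$. These have an invariant $\ge\theta^{k+1}(1-2\eta)$. Hence only the beams (\ref{beam}) survive the truncation, and at $t=-2$ they are still incoming. In the octant $\nu$ we thus have
\begin{equation}\label{data}
\bar u_3^{-\nu_3}(x)=B\,z_\nu(\beta)\,\Phi_\nu\Big(|x_1|,\frac{|x_2|}\theta,\beta\Big)\,W_3^{-\nu_3}(-2,x),\qquad\beta=\frac{2-|x|_1}{2\theta^2}\,,
\end{equation}
when $|x_1|\in J$, $|x_2|\in\theta J$ and $0<\beta\le2$. All other values of $\bar u$ are zero.

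In particular, $\bar u$ is nonnegative and compactly supported. By (\ref{up}), $v$ is bounded on compact subintervals of $[-2,0[\,$. It is therefore the unique solution with these data, and $v\ge0$. A sufficiently high power of $\S^{-1}$ maps any given point with $t<0$ to a point where $t\ge-2$ and all $\ell_\sigma<2$. Hence $u\ge0$ as well. This proves (i).
\v
{\bf 6.} Next, we check the H\"older continuity of $\bar u$. Write $\bar u=\sum_{n\ge0}\bar u^{(n)}$, where $\bar u^{(n)}$ is the part of (\ref{data}) with $\beta\in\theta^nI$. These pieces have disjoint supports. Each of them vanishes on the boundary of the region where it is given by (\ref{data}), because the weight does.

On the $n$-th region, $z_\nu$ has norm $\le\theta^{\alpha n}$ by (\ref{zn}). The functions $z_\nu$, $\Phi_\nu$ and the first factor of the weight are Lipschitz in $\ln\beta$, whose gradient with respect to $x$ is bounded by $C\theta^{-n}$. The remaining dependence on $x$ is uniformly Lipschitz. Therefore
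\[
\big|\bar u^{(n)}(x)-\bar u^{(n)}(x')\big|~\le~C\,\theta^{\alpha n}\min\Big\{1,\frac{|x-x'|}{\theta^n}\Big\}~\le~C\,|x-x'|^\alpha,
\]
with $C$ independent of $n$. For given $x,x'$, at most two of the pieces contribute to $\bar u(x)-\bar u(x')$. Hence $\bar u\in C^{0,\alpha}$.
\v
{\bf 7.} By step {\bf 4} there is a point $x^*$, with $|x^*|_1<2$, where $u(-2,x^*)=\bar u(x^*)\ne0$. The points $P_k\doteq\S^{-k}(-2,x^*)$, $k\ge0$, lie in the cone $\{d>0\}$ and converge to the origin. By the identity in (\ref{dss}),
\[
|v(P_k)|~=~|u(P_k)|~=~\theta^{-k}\,|\bar u(x^*)|~\to~\infty .
\]
Thus $v$ becomes unbounded exactly at time $t=0$. After the translation $t\mapsto t+2$, the bounds (\ref{bu}) follow from (\ref{rate}) and (\ref{up}). This proves (ii), and completes the proof of Theorem~\ref{t:main}.
\endproof

\end{document}
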